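\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\HOD}{\mathrm{HOD}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\ran}{range}

\title{The Chang model is a symmetric extension of its core model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mitchell obtained a sharp for the Chang model $\C$ from a small mouse over the reals, and asked what the core model of $\C$ is. From a weaker mouse $M$ we describe all of $\C$. Its core model $K(\R)^\C$ is an iterate of $M$, and consists exactly of the sets hereditarily ordinal definable from reals in $\C$. Once the reals are generically well ordered, $\C$ is a homogeneous symmetric extension of this core model. The two models have the same cardinals and the same sets of reals. Above $\Theta$, the regular cardinals which become singular in $\C$ are exactly the measurable ones.
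\end{abstract}

\tableofcontents

\section{Introduction}

The Chang model $\C$ is the least inner model of ZF which is closed under countable sequences \cite{Chang}. The sharp of $L$ shows that $L$ is small, and it also says what $L$ is: the lower part of an iterate of a mouse. Mitchell \cite{Mitchell} showed that $\C$ is small, using a mouse over the set $\R$ of reals with an extender of length $\kappa^{+\omega_1}$. The problem of saying what $\C$ is remained open. He conjectured that $K(\R)^\C$ is an iterate of an optimal mouse \cite[Conjecture~3.4]{Mitchell}. He asked how this iteration is defined and which cardinals it leaves measurable \cite[Questions~5.3 and~5.5]{Mitchell}. He also noted that his forcing does not decide which cardinals survive in $\C$.

We determine this core model, and show that it accounts for the whole of $\C$.

\begin{definition}\label{def:mouse}
A \emph{Chang mouse} is a mouse whose last extender $E$, with critical point $\kappa$, has natural length $\nu=\kappa^{+(\omega+1)}$ as computed in the mouse, and which satisfies two further conditions:
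\begin{enumerate}
\item $\cf^V(\nu)>\omega$;
\item the initial segment of height $\nu$, with $E$ as a predicate, is a model of ZF with collection but without power set.
\end{enumerate}
We identify the mouse with the structure in (2).
\end{definition}

Any mouse with a longer extender yields a Chang mouse, so Mitchell's hypothesis is more than sufficient. We write $\Omega$ for the class of ordinals, and $M_\Omega$ for the result of applying the last extender of $M$ $\Omega$ times.

\begin{theorem}[Main Theorem]\label{thm:main}
Suppose that there is a Chang mouse over $\R$. Let $M$ be one of least height, closed under countable sequences, and let $W=K(\R)^\C$.
\begin{enumerate}
\item $W$ is an iterate, without drops, of $M_\Omega|\Omega$. The iteration is definable in $L(M)[\{\lambda\mid\cf(\lambda)=\omega\}]$.
\item $W$ is the class of sets which are hereditarily ordinal definable from reals in $\C$. Moreover $\HOD^\C=\HOD^W$.
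\item If $g$ is a generic well ordering of $\R$ by countable conditions, then $\C[g]$ is an increasing union of homogeneous symmetric extensions of $W[g]$, by forcings uniformly definable in $W[g]$.
\item $\mathcal P(\R)\cap\C=\mathcal P(\R)\cap M$, and the Chang model of $M|\kappa$ is an elementary submodel of $\C$.
\item $\C$ and $W$ have the same well ordered cardinals. For a regular cardinal $\delta>\Theta^W$ of $W$ the following are equivalent: $\delta$ is measurable in $W$; $\delta$ is singular in $\C$; $\cf^V(\delta)=\omega$.
\end{enumerate}
\end{theorem}

Clause (1) is the conclusion of Mitchell's conjecture, with $M$ as the optimal mouse. The proof shows that $M\notin\C$, although every set of reals in $M$ is in $\C$. Clause (5) answers his Question~5.5 above $\Theta$. The restriction is needed, since $\omega_1$ is measurable if $W$ satisfies determinacy. Together with (1), it also shows that the iteration must move the critical points of uncountable cofinality in $M_\Omega$, as anticipated in \cite[Section~3.1]{Mitchell}.

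Sections~\ref{sec:lower} and~\ref{sec:upper} prove the analogous theorem inside an extender model with no Chang mouse, such as $M|\kappa$. The main point is that the theory of $\C$, with ordinal parameters, is definable in its core model by a fixed formula. Section~\ref{sec:mainlemma} carries this description up the iteration of $M$. There we show that no game of finite length can distinguish a long stretch of that iteration from a single step of it.

\subsection{Comparison with earlier work}

Mitchell represents certain submodels of $\C$ inside generic extensions by a version of Gitik's short extender forcing \cite{Gitik}. We use neither his theorem nor that forcing, and we do not discuss indiscernibles. We do borrow two ideas of Gitik which are central to \cite{Mitchell}. One is the recovery of an extender from threads \cite{GM}; Section~\ref{sec:lower} sharpens the lower bound which Mitchell obtained in this way. The other is to compare the $n$th terms of two sequences by a game whose length tends to infinity with $n$. Our types are a form of Gitik's relations $\leftrightarrow_n$.

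The prototype of the Main Theorem is the work of Bukovsk\'y \cite{Buk} and Dehornoy \cite{Deh} on Prikry sequences over iterated ultrapowers; see also \cite{Hayut}. Welch \cite{Welch} has a description of a similar kind for $L[\mathrm{Card}]$. Our formula for the theory of $\C$ is modelled on the $*$-map in Woodin's computation of $\HOD^{L[x,G]}$ \cite{SW}. Determinacy in $\C$ has been proved from much stronger hypotheses by Woodin and by Gappo and Sargsyan \cite{GS}, by methods which do not identify the model.

\subsection{Notation}

Cofinalities without a superscript are computed in $V$. We write $N|\gamma$ for the initial segment of $N$ of height $\gamma$, without its last extender.

Let $g$ be as in the Main Theorem, and let $A\subseteq\omega_1$ code $g$. No countable sequences are added by $g$. The usual translation $N\mapsto N[g]$ turns mice over $\R$ into mice over $A$, level by level, and preserves the extenders, cardinals and regular cardinals from $\Theta$ on. As in \cite{Mitchell}, we use it to make sense of $K(\R)^\C$: this is the extender model over $\R$ whose translation is the core model of $\C[g]$ over $A$.

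\emph{Until further notice we work in $V[g]$ and suppress $A$.} Thus mice are built over $A$, definitions may mention $A$, and $\C$ means $\C[g]$. Each real is then definable from an ordinal. Put $\C_0=\omega_1\cup\{A\}$ and $\C_{\gamma+1}=\mathrm{Def}(\C_\gamma)\cup[\gamma]^{\le\omega}$, and take unions at limits. Let $S_\kappa$ be the set of countable bounded subsets of $\kappa$.

We use Mitchell--Steel indexing \cite{Outline}. Apart from Lemma~\ref{lem:mice}(1), our extenders have natural length at most $\kappa^{+(\omega+1)}$. Iteration trees are then linear except for finite side branches, which we suppress as follows. An \emph{extender of $N$} is the last term of a finite sequence $F_0,\dots,F_l$ of total extenders with a common critical point, where $F_0$ is on the sequence of $N$ and $F_{i+1}$ is on the sequence of $\Ult(N,F_i)$ beyond $\lh(F_i)$.

Order these extenders by critical point and then by the Mitchell order, which is the Kleene--Brouwer order of the sequences. This gives a well order $\lhd$. The extenders of $\Ult(N,F)$ with critical point at most $\crit(F)$ are exactly the $\lhd$-predecessors of $F$. A normal iteration without drops is now linear, with strictly increasing critical points, and a comparison uses the $\lhd$-least disagreement. We write $Q_F$ for the mouse $(\Ult(N,F)|\lh(F),F)$.

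\subsection{Some basic facts}

\begin{lemma}\label{lem:mice}
\begin{enumerate}
\item If a mouse has an extender of natural length greater than its $\kappa^{+(\omega+1)}$, then there is a Chang mouse.
\item Every Chang mouse has an elementary submodel closed under countable sequences.
\item If $M$ is as in the Main Theorem, then $M|\kappa$ contains no Chang mouse, even after translation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The restriction of the extender to $\kappa^{+(\omega+1)}$ belongs to the mouse. It gives a structure as in Definition~\ref{def:mouse}(2), whose height is regular in the mouse. The $\omega_1$st elementary initial segment of this structure is a Chang mouse.

(2) Let $\beta_i$, for $i<\omega_1$, be the heights of the first $\omega_1$ elementary initial segments. Let $X_i$ be the hull of $\omega_1\cup\{\beta_l\mid l<i\}$ in the $i$th of them. Then $X_i$ is an element of $X_{i+1}$ and has size $\omega_1$ there. Since all reals are present, $\bigcup_iX_i$ is closed under countable sequences. For mice over $\R$, use $\R$ in place of $\omega_1$.

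(3) An extender model of ZFC is a universal weasel in itself. So a Chang mouse in $M|\kappa$ would have an iterate $Q$, again a Chang mouse, which is a proper initial segment of an iterate $P$ of $M|\kappa$. If there is a drop on the way to $P$, then $P$ projects below the height of $Q$. No $J_i(Q)$ with $i$ countable does so, since that height has uncountable cofinality. Hence in any case $P$ sees that $Q$ has $\omega_1$ elementary initial segments. The existence of such a $Q$ is a $\Sigma_1$ fact and passes down the iteration. Thus a proper initial segment of $M$ is a Chang mouse, a contradiction.
\end{proof}

We need the following standard facts, relativized to $A$. They hold in any model of ZFC with no Chang mouse, since such a model is below $0^\P$.
\begin{itemize}
\item[(K1)] $K$ exists and is unchanged by set forcing, and $\cf(\lambda^{+K})\ge|\lambda|$ for $\lambda\ge\omega_3$. The same holds for core models over larger sets \cite{JS,MS}.
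\item[(K2)] If $\lambda\ge\omega_3$ is a cardinal of $K$, then any mouse which extends $K|\lambda$, is sound above $\lambda$, and projects to $\lambda$ or below, is an initial segment of $K$ \cite[Lemma~3.5]{GSS}. It follows that an iterable extender model of ZFC satisfies $V=K$.
\item[(K3)] Every universal weasel is a normal iterate of $K$ without drops, and a definable elementary embedding of $K$ into it is the iteration map. Every mouse is a normal iterate, without drops, of its core. See \cite[Chapters~7 and~8]{Zeman} and \cite[\S8]{CMIP}.
\end{itemize}
Iterability of our mice is absolute to transitive models of ZFC containing $\omega_1$. A \emph{small universe} is a model of ZFC${}+V=K+{}$``there is no Chang mouse''. Thus $M|\kappa$ is a small universe.

Finally we recall Woodin's symmetric form of Vop\v enka's forcing. A \emph{condition} is a tuple $p=(\lambda,n,\gamma,\varphi,\vec\xi)$, with $\lambda<\gamma$, such that
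\[
[p]=\{\vec s\in([\lambda]^{\le\omega})^n\mid \C_\gamma\models\varphi(\vec s,\vec\xi)\}
\]
is not empty. Put $p\le q$ if the projection of $[p]$ to the coordinates of $q$ is contained in $[q]$. Let $P_\kappa$ consist of the conditions with entries below $\kappa$.

\begin{lemma}\label{lem:vop}
Let $N$ be a transitive model of $\mathrm{ZFC}^-$ and $\kappa$ a limit cardinal of $N$. Assume:
\begin{enumerate}
\item[(a)] the theory of the $\C_\gamma$, $\gamma<\kappa$, with ordinal parameters, belongs to $N$;
\item[(b)] each bounded subset of $\kappa$ in $N$ is definable from ordinals over some $\C_\gamma$ with $\gamma<\kappa$;
\item[(c)] for each $\lambda<\kappa$ there is $\eta<\kappa$ such that every $p\in P_\kappa$ with first entry $\lambda$ is equivalent to a member of $P_\eta$.
\end{enumerate}
Then $N(S_\kappa)$ is a symmetric extension of $N$ by $P_\kappa$. For $y\in N$, it satisfies $\varphi(y,\vec s)$ if and only if this is forced by some $p$ with $\vec s\in[p]$. Statements about $y$ alone are decided by the trivial condition. Each set of ordinals in $N(S_\kappa)$ lies in an extension of $N$ by a forcing of size less than $\kappa$.
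\end{lemma}

\begin{proof}
Let $D\in N$ be dense, and fix $\lambda$ and $n$. By (c) and (b), the set of $\vec s\in([\lambda]^{\le\omega})^n$ which do not extend to a member of any $[p]$, $p\in D$, is definable from ordinals over some $\C_\gamma$ with $\gamma<\kappa$. By density it is empty. Hence a generic enumeration of $S_\kappa$ in order type $\omega$, beginning with any given $\vec s$, yields an $N$-generic filter on $P_\kappa$. All these enumerations give the same model $N(S_\kappa)$. The assertions about forcing follow by permuting coordinates. A set of ordinals definable from $y$ and $\vec s$ is computed from $\{p\in P_\eta\mid\vec s\in[p]\}$. The same density argument shows that this is generic for the conditions in $P_\eta$ with the given $\lambda$ and $n$.
\end{proof}

\section{The lower bound}\label{sec:lower}

In this section $V$ is a small universe. Put $H=\HOD^\C$ and $W=K^H$. For a countable set $s$ of ordinals, $H_s=\HOD^\C_s$ is a set generic extension of $H$. So $K^{H_s}=W$. Every set of ordinals in $\C$ lies in some $H_s$. Thus (K1) and (K2) give, for cardinals $\lambda\ge\omega_3$ of $W$:
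\begin{itemize}
\item[(W1)] $\cf(\lambda^{+W})>\omega$.
\item[(W2)] A mouse in $\C$ which extends $W|\lambda$, is sound above $\lambda$, and projects to $\lambda$ or below, is an initial segment of $W$.
\end{itemize}

We first check that $W$ is not moved in comparison.

\begin{lemma}\label{lem:still}
$W$ is the limit of a normal iteration, without drops, either of $V$ or of a set mouse $R$. In the second case the iteration has length $\Omega$, and is above some $\lambda_0>\omega_3$ such that $R$ is sound above $\lambda_0$ and projects to $\lambda_0$ or below.
\end{lemma}

\begin{proof}
Let $\lambda>\omega_3$ be a successor cardinal and cutpoint of $W$. Let $R_\lambda$ be the least level of the core model $K(W|\lambda)$ of $V$ which defines a subset of $\lambda$ not in $W$. If there is no such level, let $R_\lambda=K(W|\lambda)$. We regard $R_\lambda$ as a premouse extending $W|\lambda^{+W}$. It has the same subsets of $\lambda$ as $W$, and it is iterable above $\lambda$.

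We claim that it is iterable. Take a countable elementary submodel $\bar R$ of $R_\lambda$, or of a large level if $R_\lambda$ is a weasel. Let $\tilde R$ be the lift-up of $\bar R$ to $W|\lambda$, formed with the largest degree whose projectum exceeds $\lambda$. Then $\tilde R$ embeds into $R_\lambda$, so it is iterable above $\lambda$. It is coded by a countable union of subsets of $\lambda$ from $R_\lambda$, so it belongs to some $H_s$. There $W$ is universal for mice over $W|\lambda$. Hence $\tilde R$ embeds into an initial segment of an iterate of $W$, and $\bar R$ is iterable.

If $R_\lambda$ is a weasel then it is universal, and so is an iterate of $V$ by (K3). If this happens for unboundedly many $\lambda$, the first alternative holds.

Otherwise, among the large $\lambda$, choose $\lambda_0$ so that $R=R_{\lambda_0}$, with its degree, is least in the mouse order. For $\lambda>\lambda_0$ compare $R$ with $R_\lambda$. Minimality says that $R_\lambda$ is not lower. Neither is $R$ lower, since its new subset of $\lambda_0$ is not in $R_\lambda$. So $R$ is the core of $R_\lambda$ over $W|\lambda_0$, and $R_\lambda$ is an iterate of $R$ by (K3). This gives the second alternative.
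\end{proof}

Let this iteration have models $M_\nu$, maps $i_{\mu,\nu}$ and extenders $F_\nu$. Put $\kappa_\nu=\crit(F_\nu)$ and $\sigma_\nu=\sup_{\mu<\nu}\lh(F_\mu)$.

\begin{lemma}\label{lem:threads}
Let $Q=Q_{F_\nu}$ and $\kappa=\kappa_\nu$.
\begin{enumerate}
\item $Q\notin\C$, and $\rho_\omega(Q)\le(\kappa^{+k})^Q$ for some $k<\omega$.
\item Suppose that $\cf(\nu)=\omega$, and let $G_\mu$ be the preimage of $F_\nu$ in $M_\mu$. Then $F_\mu\lhd G_\mu$ for all sufficiently large $\mu<\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The height of $Q$ is a successor cardinal of $W$. So $Q\notin\C$ by (W2), and the successor cardinals of $Q$ above $\kappa$ have uncountable cofinality by (W1).

Put $\rho=\max(\rho_\omega(Q),\kappa)$. The mouse $Q$ is sound above $\rho$, so it is determined by its master code on $\rho$. If $\rho=(\kappa^{+\omega})^Q$, this code is a countable union of members of $W$, and $Q\in\C$. If $\rho=(\kappa^{+(\omega+1)})^Q$, then $Q$ is a Chang mouse. This proves (1).

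Suppose that (2) fails at stages $\mu_n$ cofinal in $\nu$. Then $G_{\mu_n}$ has critical point $\lambda_n=\kappa_{\mu_n}$. Let $Q_n=Q_{G_{\mu_n}}$, and let $i_n\colon Q_n\to Q$ be the induced maps. We may assume either that $G_{\mu_n}\lhd F_{\mu_n}$ for all $n$, or that $G_{\mu_n}=F_{\mu_n}$ for all $n$. In the first case $Q_n\in W$. In the second, $Q_n$ without its last extender is in $W$. For $z\in Q$ let $t_z(n)=i_n^{-1}(z)$. We consider such sequences modulo finite sets.

We claim that the map $\xi\mapsto t_\xi$ on $\rho$ is in $\C$. For $X\subseteq\kappa$ we have $t_X(n)=X\cap\lambda_n$. Let $\delta=(\kappa^{+l})^Q$ with $l>0$, and suppose that the threads of subsets of the preceding cardinal are known. By coding, so are those of ordinals below $\delta$ and of bounded subsets of $\delta$. Since $\cf(\delta)>\omega$, the $t_\zeta$ with $\zeta<\delta$ are cofinal in $\prod_nt_\delta(n)$. Hence for $X\subseteq\delta$ in $Q$, the thread $t_X$ is the only sequence of subsets $x_n\in Q_n$ of $t_\delta(n)$ such that, for every $\zeta<\delta$,
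\[
x_n\cap t_\zeta(n)=t_{X\cap\zeta}(n)\quad\text{for all large }n.
\]
Indeed, the least differences between two such sequences would be bounded by some $t_\zeta$. Finitely many such steps prove the claim.

Next, $\C$ can compute $\{n\mid Q_n\models\varphi(\vec x(n))\}$ modulo finite sets, for $\vec x$ from $\prod_nQ_n$. This is trivial in the first case. In the second, consider an atomic formula $X_n\in(G_{\mu_n})_{a_n}$. Because $\cf(\kappa^{+Q})>\omega$, there are a $\kappa$-sequence $Y\in Q$ and ordinals $u_n<\lambda_n$ such that $X_n$ is the restriction of $Y_{u_n}$ to $\lambda_n$ for all large $n$. For any such $Y$ and $u_n$, the formula is eventually equivalent to $a_n\in Y_{u_n}$. Connectives are Boolean operations. The value of an existential formula is the largest value of an instance, and $\C$ contains all the instances.

It follows that $\C$ contains the master code of $Q$, contrary to (1).
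\end{proof}

\begin{corollary}\label{cor:bound}
Let $\theta$ be regular, $\mu<\theta$, and $X\in M_\mu$ a transitive set with $|X|^+<\theta$. If $F_{\mu'}\in i_{\mu,\mu'}(X)$ whenever $\mu\le\mu'<\nu$, then $|i_{\mu,\nu}(X)|<\theta$.

The iteration therefore starts from $V$ and gives an elementary embedding $\pi\colon V\to W$, with $\pi[\kappa]\subseteq\kappa$ for all inaccessible $\kappa$.
\end{corollary}

\begin{proof}
Before stage $\theta$ the images of $X$ have size less than $\theta$. If $\nu\ge\theta$, Fodor's lemma gives a stationary set of stages of cofinality $\omega$ whose extenders are images of one another. A member of this set which is also a limit of it contradicts Lemma~\ref{lem:threads}(2). The same argument, with $R$ in place of $X$, excludes the second case of Lemma~\ref{lem:still}.
\end{proof}

Two more properties of the iteration will be needed.

\begin{lemma}\label{lem:cover}
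Let $Q=Q_F$ be sound, with $\kappa=\crit(F)$ and $\rho_\omega(Q)\le(\kappa^{+k})^Q$. There is a finite set $D$, each of whose members is a successor cardinal of $Q$ above $\kappa$ or the height of $Q$, with the following property. Suppose that $\mathcal F$ is a filter on $I$, and that every function from $I$ into a member of $D$ is bounded $\mathcal F$-almost everywhere. Then for every function $b$ from $I$ into the generators of $F$ there is $h\in Q$, with domain $\kappa$, such that $b(x)\in\ran(h)$ almost everywhere.
\end{lemma}

\begin{proof}
Descend to $\kappa$ in finitely many steps, first through the projecta of $Q$ and then through the cardinals $\kappa^{+l}$. At a step from $\alpha$ to $\alpha'$, the ordinal $\alpha$ is an increasing union of sets in $Q$ of size $\alpha'$, and the length of the union has the same cofinality as $(\alpha')^{+Q}$. For projecta, these sets are the $\Sigma_1$ hulls of $\alpha'$ and the standard parameter in the proper initial segments of the reduct. Put each $(\alpha')^{+Q}$ into $D$. At each step $b$ lies almost everywhere in one set of the union.
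\end{proof}

When $F=F_\nu$, the members of $D$ are successor cardinals of $W$ and so have uncountable cofinality.

\begin{lemma}\label{lem:cof}
Let $\delta\ge\sigma_\nu$ be an uncountable regular cardinal of $M_\nu$ with $\cf(\delta)=\omega$. Then $\nu$ is a limit ordinal and $\delta=\sigma_\nu$. There are cofinally many $\mu<\nu$ with $i_{\mu,\nu}(\kappa_\mu)=\delta$ and $\cf(\kappa_\mu)>\omega$.
\end{lemma}

\begin{proof}
Any countable subset of $M_\nu$ is covered by the range of a function $i_{0,\nu}(f)$ on $[\sigma_\nu]^{<\omega}$. So regular cardinals of $M_\nu$ above $\sigma_\nu$ have uncountable cofinality. Thus $\delta=\sigma_\nu$, and $\nu$ is a limit by (W1).

The iteration is continuous at the preimages of $\delta$ except when they are critical points. This must therefore happen cofinally often. Immediately after it happens, the preimage is above the generators and has uncountable cofinality. It keeps this cofinality until it is next a critical point.
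\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{Defining the theory of $\C$ in $W$}

We continue to work in a small universe. Let $T$ be a class of finite tuples of ordinals which records
\begin{enumerate}
\item the true statements $\C_\gamma\models\varphi(\vec\xi)$, and
\item the pairs $(\lambda,\eta)$ such that, for every $n$, each subset of $([\lambda]^{\le\omega})^n$ which is ordinal definable in $\C$ is definable from ordinals over some $\C_\gamma$ with $\gamma<\eta$.
\end{enumerate}
We write $T|\kappa$ for the part of $T$ with entries below $\kappa$. Put
\[
\tau=\{t\mid\pi(t)\in T\}.
\]
This definition can be made in any small universe $N$, where it gives a class $\tau^N$.

\begin{theorem}\label{thm:small}
In a small universe, $T=\tau^W$. Hence $\HOD^\C=W$.
\end{theorem}

The second assertion follows from the first, because every set of ordinals in $H$ can be read from $T$.

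A hull closed under countable sequences shows that $(\lambda,|\lambda^\omega|^+)\in T$ for uncountable $\lambda$. By Corollary~\ref{cor:bound}, it follows that if $\kappa$ is inaccessible and $\lambda<\kappa$, then $(\lambda,\eta)\in\tau$ for some $\eta<\kappa$.

\begin{definition}
Let $N$ be an inner model into which $V$ is elementarily embedded. Let $\kappa$ be inaccessible, or a limit of inaccessibles, in $N$. The pair $(N,\kappa)$ is a \emph{node} if
\begin{enumerate}
\item $N|\kappa=W|\kappa$ and $\tau^N|\kappa=T|\kappa$;
\item $N(S_\kappa)$ contains every countable set of ordinals;
\item $W$ is a normal iterate of $N$ without drops.
\end{enumerate}
Whenever (3) holds we write $\pi_N$ for the iteration map, and call $N$ \emph{correct} if $\pi_N^{-1}[T]=\tau^N$.
\end{definition}

By (1) and the preceding remark, Lemma~\ref{lem:vop} applies to a node, and $N$ can read $P_\kappa$ from $\tau^N$. By (2), the model $N(S_\kappa)$ computes $\C$, $T$, $W$ and $\pi_N$.

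For inaccessible $\kappa$, let $B(\kappa)$ be the following first order statement:
\begin{quote}
The forcing read from $\tau|\kappa$ forces that, in its symmetric extension, the core model of the Chang model is a normal iterate of the ground model without drops, and the iteration map pulls the $T$ of the extension back to the $\tau$ of the ground model.
\end{quote}
Thus, for a node with $\kappa$ inaccessible,
\begin{equation}\label{eq:B}
N\text{ is correct}\iff N\models B(\kappa).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Observe that $(M_\nu,\kappa)$ is a node if $M_\nu$ is correct, $\sigma_\nu\le\kappa\le\kappa_\nu$, and $\kappa$ is inaccessible in $M_\nu$ with $\cf(\kappa)>\omega$.

Let $\bar\kappa$ be the least inaccessible at which $B$ fails, and let $\bar\nu$ be least with $\kappa_{\bar\nu}\ge i_{0,\bar\nu}(\bar\kappa)$. If $B$ never fails, let $\bar\nu$ be the length of the iteration. (At a final stage we take $\kappa_\nu=\Omega$.) We show by induction that $M_\nu$ is correct for $\nu\le\bar\nu$.

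This suffices. If $\bar\kappa$ existed then $(M_{\bar\nu},i_{0,\bar\nu}(\bar\kappa))$ would be a correct node, contradicting \eqref{eq:B}. So every $M_\nu$ is correct, and $T=\tau^W$ by passing to the limit.

The model $M_0$ is correct by the definition of $\tau$, and correctness passes to direct limits. Suppose that $\nu<\bar\nu$ and that $M_\mu$ is correct for $\mu\le\nu$.

\smallskip\noindent\textsc{Case 1} ($\cf(\kappa_\nu)>\omega$).
Lemma~\ref{lem:cover}, with the trivial filter on $\omega$, shows that every countable set of generators of $F_\nu$ lies in $M_{\nu+1}(S_{\kappa_\nu})$. Therefore $(M_{\nu+1},\kappa_\nu)$ is a node. It satisfies $B(\kappa_\nu)$, since $\kappa_\nu$ is below the image of $\bar\kappa$. So $M_{\nu+1}$ is correct.

\smallskip\noindent\textsc{Case 2} ($\cf(\kappa_\nu)=\omega$).
By Lemma~\ref{lem:cof}, $\cf(\nu)=\omega$. Let $G_\mu$ be the preimage of $F_\nu$, and let $D$ be given by Lemma~\ref{lem:cover} for $F_\nu$. No member of $D$ has cofinality $\kappa_\nu$ in $M_\nu$. We can therefore choose $\mu_0<\nu$ so that, for $\mu_0\le\mu<\nu$,
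\begin{itemize}
\item $F_\mu\lhd G_\mu$, by Lemma~\ref{lem:threads}(2), and
\item the preimage in $M_\mu$ of each member of $D$ has $M_\mu$-cofinality different from $\kappa_\mu$.
\end{itemize}
The iteration is continuous at these preimages, so they have uncountable cofinality in $V$.

Put $N_\mu=\Ult(M_\mu,G_\mu)$. Then $F_\mu$ is the least disagreement between $N_\mu$ and $W$. We claim that
\[
\Ult(N_\mu,F_\mu)=i_{\mu,\mu+1}(N_\mu)=N_{\mu+1},
\]
with the same embedding. Let $f\in M_\mu$ map $[\kappa_\mu]^n$ into $N_\mu$, and write $f(u)=i^{G_\mu}(f_u)(b_u)$. The sequence of the $i^{G_\mu}(f_u)$ belongs to $N_\mu$. Apply Lemma~\ref{lem:cover} in $M_\mu$ to any component ultrafilter of $F_\mu$. It shows that $u\mapsto b_u$ agrees almost everywhere with a function in $N_\mu$. Hence so does $f$, which proves the claim.

Thus the comparison of $N_\mu$ with $W$ passes through the later $N_{\mu'}$, reaches their direct limit $M_{\nu+1}$, and then follows the original iteration. By Lemma~\ref{lem:cof}, there are cofinally many $\mu$ with $\crit(G_\mu)=\kappa_\mu$ and $\cf(\kappa_\mu)>\omega$. For these, $(N_\mu,\kappa_\mu)$ is a node and $N_\mu$ is correct, exactly as in Case~1. So $M_{\nu+1}$ is correct.
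\end{proof}

\subsection{Cardinals and cofinalities}

\begin{theorem}\label{thm:card}
In a small universe, $\C$ and $W$ have the same cardinals and the same subsets of $\omega_1$. An uncountable regular cardinal of $W$ is measurable in $W$ if and only if it has cofinality $\omega$. Otherwise it is regular in $\C$.
\end{theorem}

\begin{proof}
The assertion about $\mathcal P(\omega_1)$ holds because $W|\omega_2=V|\omega_2$. Let $\delta>\omega$ be regular in $W$, and let $\nu$ be least with $\kappa_\nu\ge\delta$. Then $\delta$ is regular in $M_\nu$.

Suppose that $\cf(\delta)=\omega$. By (W1), $\delta$ is inaccessible in $W$, so $\delta\ge\sigma_\nu$. By Lemma~\ref{lem:cof} it is measurable in $M_\nu$. By Lemma~\ref{lem:threads}(2), the $\lhd$-least extender on $\delta$ is not $F_\nu$. So this extender survives in $W$.

Suppose from now on that $\cf(\delta)>\omega$. If $U\in W$ were a normal measure on $\delta$, then $(M_\nu,\delta)$ would be a node. Homogeneity gives $U\in M_\nu$. Lemma~\ref{lem:vop} also applies to $N=\Ult(M_\nu,U)$, and $N(S_\delta)$ contains all countable sets of ordinals. Hence $W\subseteq N$. This puts $U$ into its own ultrapower, which is impossible.

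It remains to see that $\delta$ is regular in $\C$. This is clear if $\nu=0$. Otherwise there are nodes $(N_n,\lambda_n)$, for $n<\omega$, and embeddings $k_n\colon N_n\to M_\nu$, with the following properties. The ranges of the $k_n$ increase and cover $M_\nu$; each $k_n$ is an initial part of the comparison of $N_n$ with $W$; and $\delta_n=k_n^{-1}(\delta)\ge\lambda_n$. Indeed:
\begin{itemize}
\item if $\cf(\nu)>\omega$, use $(M_\nu,\sigma_\nu)$ for all $n$;
\item if $\cf(\nu)=\omega$, use $(M_\mu,\kappa_\mu)$ for a cofinal sequence of successor ordinals $\mu$;
\item if $\nu$ is a successor, use the nodes from Case~1 or Case~2 above.
\end{itemize}
Since $\cf(\delta)>\omega$, we may assume that each $k_n[\delta_n]$ is cofinal in $\delta$.

Let $f\colon\lambda\to\delta$ be in $\C$, with $\lambda<\delta$. For $k_n(\xi)<\lambda$ let $f_n(\xi)$ be the least $\eta$ with $f(k_n(\xi))<k_n(\eta)$. Then $f_n\in N_n(S_{\lambda_n})$, so $f_n$ lies in an extension of $N_n$ by a forcing of size less than $\delta_n$. Hence $f_n$ is bounded by some $\eta_n<\delta_n$. Now $f$ is bounded by $\sup_nk_n(\eta_n)<\delta$.

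In particular all successor cardinals of $W$ are preserved, and so all cardinals are.
\end{proof}

\subsection{The Main Lemma}

We now drop the assumption that $V$ is small. Call a transitive small universe $U$ of height $\kappa$ \emph{exact} if $\C_\kappa\models\mathrm{ZF}$, the core model of $\C_\kappa$ is $U$, and $T$ as computed in $\C_\kappa$ is $\tau^U$. By Theorem~\ref{thm:small}, the core model of the Chang model of a countably closed small universe is exact.

\begin{lemma}\label{lem:exact}
If $U$ is exact, with height $\kappa$, and $U|\lambda\prec U$, then $\C_\lambda\prec\C_\kappa$ and $U|\lambda$ is exact. The union of an elementary chain of exact models, each an initial segment of the next, is exact.
\end{lemma}

\begin{proof}
Let $Z_m$ be the closed unbounded set of $\gamma$ with $\C_\gamma\prec_{\Sigma_m}\C_\kappa$. Then $\gamma\in Z_{m+1}$ if and only if $\C_\gamma\prec_{\Sigma_{m+1}}\C_{\gamma'}$ for all larger $\gamma'\in Z_m$. By induction, $Z_m$ is definable from $T$, and hence in $U$. So $\lambda\in Z_m$ for all $m$. The rest follows by elementarity.
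\end{proof}

Let $N$ be an iterate of $M$ without drops. We write $E$ for its last extender, $\kappa$ for $\crit(E)$, $j\colon N\to N'$ for the ultrapower by $E$, and $\kappa'$ for $j(\kappa)$. Note that $N\subseteq N'$, that $N'$ is closed under $\kappa$-sequences from $N$, and that $N'$ is interpretable in $N$. We call $N$ exact if $N|\kappa$ is exact.

\begin{definition}
$N$ is \emph{continuable} if the following hold.
\begin{enumerate}
\item $\C_{\kappa'}[B]\models\mathrm{ZF}$ for every $B\subseteq\kappa'$ in $N'$.
\item The core model of $\C_{\kappa'}$ is exact.
\item This core model is a normal iterate of $N'|\kappa'$, without drops and with critical points at least $\kappa$, by a map which takes $\kappa'$ into itself.
\end{enumerate}
In that case $N^+$ is the result of applying this iteration to $N'$.
\end{definition}

Let $N_0$ be obtained by applying to $M$ the iteration of $M|\kappa$ given by Section~\ref{sec:lower}. Put $N_{\gamma+1}=N_\gamma^+$, and take direct limits at limit stages. From now on $\kappa_\gamma$ denotes the critical point of the last extender of $N_\gamma$. By Lemma~\ref{lem:exact}, every $N_\gamma$ which is defined is exact. Also $\cf(\kappa_\gamma)=\omega$ if and only if $\cf(\gamma)=\omega$.

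\begin{lemma}[Main Lemma]\label{lem:main}
Every $N_\gamma$ is continuable. The iteration from $N_\gamma'$ to $N_{\gamma+1}$ can be computed from $N_\gamma$ by one of two absolute procedures, according as $\cf(\gamma)=\omega$ or not.
\end{lemma}

\begin{proof}[Proof of the Main Theorem]
By Lemma~\ref{lem:exact}, the $\C_{\kappa_\gamma}$ form an elementary chain with union $\C$. Its first member is the Chang model of $M|\kappa$. In particular $\C$ contains no Chang mouse. The core model of $\C$ is $W=\bigcup_\gamma N_\gamma|\kappa_\gamma$, and $T=\tau^W$. The conclusions of Theorems~\ref{thm:small} and~\ref{thm:card} about $\HOD$, cardinals and cofinalities are first order in $\C$, so they hold. Lemma~\ref{lem:vop} applies to $W$ at each $\kappa_\gamma$, and $\C=\bigcup_\gamma W(S_{\kappa_\gamma})$. This gives (3).

Because $N'$ is closed under $\kappa$-sequences from $N$, an iteration based on $N|\kappa$ commutes with ultrapowers by $E$. We may therefore perform all the ultrapowers by $E$ first. The remaining iterations then form an iteration of $M_\Omega|\Omega$, without drops, whose limit is $W$. The second sentence of the Main Lemma gives its definability.

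Finally we remove $g$, and return to the meaning of $\C$ and $W$ in the statement of the theorem. The iteration does not depend on $g$, so (1) follows. Suppose that $X\subseteq\Omega\times\R$ is ordinal definable from a real in $\C$, or that $X$ is any set of reals in $\C$. Then $X\in W[g]$. Since $X\in\C$ and $g$ is generic over $\C$, we get $X\in W$. Conversely, $W$ is definable in $\C$ and each of its members is ordinal definable from a real. This gives the first part of (2), and (4).

The equation $T=\tau^{W[g]}$ and the homogeneity of the collapse show that a set of ordinals which is ordinal definable in $\C$ is ordinal definable in $W$. The converse is clear, so $\HOD^\C=\HOD^W$. Clause (5) follows from Theorem~\ref{thm:card} for cardinals from $\Theta$ on, and from (4) for smaller ones.
\end{proof}

\section{The proof of the Main Lemma}\label{sec:mainlemma}

The difficulty is at stages of cofinality $\omega$, where there are new countable sequences. We shall show that the first order facts about these sequences depend only on types of finite rank. Then we shall find, inside $M$, an iteration which has the same types and to which Section~\ref{sec:upper} applies.

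\subsection{Steps and their types}

For an exact iterate $N$ of $M$ put
\[
\cN=N(S_\kappa),\qquad\cU=N'(S_\kappa).
\]
Lemma~\ref{lem:vop} applies to both. They have the same subsets of $S_\kappa^m$, and $\cU$ is interpretable in $\cN$. If $\cf(\kappa)>\omega$ then both are closed under countable sequences, because $M$ is.

Let $e\colon N\to\tilde N$ be an iteration map with critical point $\kappa$ between exact iterates. By Lemma~\ref{lem:vop}, it lifts to elementary embeddings $\cN\to\tilde\cN$ and $\cU\to\tilde\cU$ which fix the members of $S_\kappa$. In all the iterations we use, the generators are below $e(\kappa)$. So every member of either target has the form $e(f)(s)$ with $s\in S_{e(\kappa)}$.

If $\kappa$ and $e(\kappa)$ have uncountable cofinality, we call the lifted map a \emph{step}, and the members of $S_{e(\kappa)}$ its \emph{points}. For an $m$-tuple $\vec x$ of points define
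\begin{align*}
\tp_0(\vec x)&=\{X\in\cN\mid X\subseteq S_\kappa^m\text{ and }\vec x\in e(X)\},\\
\tp_{k+1}(\vec x)&=\{\tp_k(\vec x,y)\mid y\text{ is a point}\}.
\end{align*}
We call $k$ the \emph{rank} of the type, and write $\tp_k(e)$ for the type of the empty tuple. A type determines its \emph{reducts} of lower rank. It also determines the types of subtuples, and the type of $\vec x$ together with any point $e(f)(\vec x)$.

If $N$ is continuable and $\cf(\kappa)>\omega$, the step $\cN\to\cN^+$ is the \emph{$E$-step}. It is interpretable in $\cN$, since $\cU$ contains all countable sets of its ordinals. For the same reason, continuability is here a first order property of $\cN$.

The types realized in the $E$-step, the \emph{$E$-types}, therefore belong to $\cN$. We write $t_k$ for the rank $k$ type of the empty tuple. Each $t_k$ is definable in $\cN$. By countable closure, the sequence of the $t_k$ and the set of all $E$-types belong to $\cN$. They are preserved by steps. We use the same symbols for their images.

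We next check that $N_0$ is continuable. The model $V^1=M'|\kappa'$ is a countably closed small universe, and $M|\kappa\prec V^1$. Let $M_\nu$, $F_\nu$, $i_{\mu,\nu}$ describe its iteration from Section~\ref{sec:lower}, applied to all of $M'$, and let $W^1$ be the core model so obtained. Call $\nu$ a \emph{$\kappa$-stage} if $\crit(F_\nu)=i_{0,\nu}(\kappa)$ and this ordinal has uncountable cofinality. Let $\nu^*$ be the first stage after which the image of $\kappa$ is not moved.

If $\nu$ is a $\kappa$-stage or is $\nu^*$, let $N^\nu$ be the image of $M$, with its predicate $E$, in $M_\nu$. Then $(N^\nu)'=M_\nu$. The lower part of $N^\nu$ is an elementary initial segment of $W^1$, so $N^\nu$ is exact by Lemma~\ref{lem:exact}. It is also continuable, and
\begin{equation}\label{eq:absorb}
(N^\nu)^+\text{ is the final model of the iteration, whatever $\nu$ is.}
\end{equation}
The first $\kappa$-stage $\nu_0$ has $N^{\nu_0}=N_0$. Consequently, by elementarity, $N_\gamma$ is continuable whenever it is defined and $\cf(\gamma)\ne\omega$.

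\subsection{Compositions and unions}

\begin{lemma}\label{lem:comp}
There are definable operations $\Gamma_k$ with the following property. Let $e\colon\cN\to\tilde\cN$ and $\tilde e$ be consecutive steps, with tuples $\vec x$ and $\vec y$ of points respectively. If $\tp_k(\vec x)\in\cN$ and $\tp_k(\vec y)=e(f)(\vec x)$, then the type of $(\vec x,\vec y)$ for the step $\tilde e\circ e$ is $\Gamma_k(\tp_k(\vec x),f)$.
\end{lemma}

\begin{proof}
For $k=0$, a set $X$ is in the type if and only if $\{u\mid X_u\in f(u)\}\in\tp_0(\vec x)$, where $X_u$ is the section of $X$ at $u$.

For rank $k+1$, a further point $z$ of the composition is a point of $\tilde e$. We have $\tp_k(\vec y,z)=e(f')(\vec x,x')$ for some $f'\in\cN$ and some point $x'$ of $e$. The pairs $(\tp_k(\vec x,x'),f')$ which arise in this way are exactly the $(t,f')$ such that $t\in\tp_{k+1}(\vec x)$ and $f'(u,u')\in f(u)$ almost everywhere for the rank $0$ reduct of $t$. Apply $\Gamma_k$ to all these pairs, and delete the coordinate $x'$.
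\end{proof}

We write a constant function $f$ as its value. Define in $\cN$
\[
u_0=t_0,\qquad u_{l+1}=\{\Gamma_l(t,u_l)\mid t\in t_{l+1}\}.
\]

\begin{lemma}\label{lem:union}
Let the step $e$ be the direct limit of a chain of steps. Suppose that from each model of the chain there are steps of rank $k$ type $t_k$ to cofinally many later models. Then $\tp_k(e)=u_k$.
\end{lemma}

\begin{proof}
We prove $\tp_l(e)=u_l$ by induction on $l\le k$, for all such chains at once. A point $x$ of $e$ is a point of an initial step of type $t_k$. The remainder of the chain has rank $l$ type $u_l$. So the rank $l$ type of $x$ for $e$ is $\Gamma_l(t,u_l)$, where $t\in t_{l+1}$ is its type for the initial step. Every $t\in t_{l+1}$ occurs.
\end{proof}

\subsection{The Prikry property}

Fix steps $e_n\colon\cN^n\to\cN^{n+1}$, for $n<\omega$, starting from a continuable model. Let $\lambda_n$ be their critical points and $\lambda=\sup_n\lambda_n$. Let $N^\omega$, $\cN^\omega$ and $\cU^\omega$ be the direct limits. A member of $\cU^\omega$ \emph{appears at $n$} if it has a preimage in $\cU^n$. We identify it with that preimage.

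\begin{definition}\label{def:tame}
The chain is \emph{tame} if
\begin{enumerate}
\item $\tp_{r(n)}(e_n)=t_{r(n)}$ for some function $r$ tending to infinity, and
\item every countable subset of $\lambda$ is contained in a countable $a\subseteq\lambda$ such that, for all $n$ and $k$, the rank $k$ type of $a\cap\lambda_{n+1}$ for $e_n$ has the form $f(a\cap\lambda_n)$, where $f\in\cN^0$.
\end{enumerate}
For such $a$ we put $\hat a=\langle a\cap\lambda_{n+1}\mid n<\omega\rangle$.
\end{definition}

Assume that the chain is tame. A \emph{sequence} will mean a sequence $\langle x_n\mid n<\omega\rangle$ from $S_\lambda$ such that $x_n$ is a point of $e_n$ for all large $n$. An $m$-tuple $\vec x$ of sequences is regarded as a sequence of $m$-tuples.

A \emph{stem} is a finite sequence from $S_\lambda^m$. A \emph{description} is a function $d\in\cU^\omega$ which assigns to each stem $u$ an $E$-type of $m$-tuples, whose rank depends only on $|u|$ and tends to infinity with it. We say that $\vec x$ \emph{follows $d$ from $n$ on} if $d$ and $\vec x\res n$ appear at $n$ and, for every $l\ge n$, the tuple $\vec x_l$ has type $d(\vec x\res l)$ for $e_l$. We call $\vec x$ \emph{described} if it follows some description from some point on. The empty tuple is described, by (1).

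A description $d'$ of $(m+1)$-tuples \emph{refines $d$ beyond $n$} if, for every stem $u'$ of length at least $n$, the value $d'(u')$ is a reduct of a member of $d(u)$. Here $u$ is $u'$ with the last coordinate deleted. We use two observations.

\begin{itemize}
\item[(R1)] If $\vec x$ follows $d$ and $(\vec x,y)$ is described, then $(\vec x,y)$ eventually follows a refinement of $d$. To obtain one, lower the ranks, and replace each unsuitable value by the type of the extension of $d(u)$ by $\emptyset$.
\item[(R2)] If $\vec x$ is described, and $a$ is as in (2) and contains all entries of $\vec x$, then $(\vec x,\hat a)$ is described. Indeed $\vec x_l$ is obtained from $a\cap\lambda_{l+1}$ using a real, so their joint type is a function of the preceding entry $a\cap\lambda_l$. These functions, for all $l$, form a member of $\cN^0$. If $\vec x$ follows $d$ from $0$ on, with positive ranks, we thus obtain a refinement which is followed from $0$ on and has ranks one less.
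\end{itemize}

Let $\mathcal L$ be the infinitary language of $\cU^\omega$ with atomic formulas $\vec v\res l\in Y$, for $Y\in\cU^\omega$. It is closed under negation, disjunctions of sets of formulas in $\cU^\omega$, and $\exists v$. We interpret it on described tuples. In particular, $\exists v\,\varphi(\vec x,v)$ means that $\varphi(\vec x,y)$ holds for some $y$ such that $(\vec x,y)$ is described.

\begin{lemma}[Prikry property]\label{lem:prikry}
There are sets $\|\varphi\|_d$ of stems, defined in $\cU^\omega$ from the set of $E$-types without reference to the chain, with the following property. If $\varphi$ appears at $n$ and $\vec x$ follows $d$ from $n$ on, then
\[
\varphi(\vec x)\iff\vec x\res n\in\|\varphi\|_d.
\]
\end{lemma}

\begin{proof}
``Almost all successors of $u$'' refers to the ultrafilter which is the rank $0$ reduct of $d(u)$. Call a set of stems \emph{stable} if it contains a stem exactly when it contains almost all of its successors.

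Suppose that $D$ contains almost all successors of each of its members. Put $D_0=D$, and let $D_{l+1}$ consist of the stems with almost all successors in $D_l$. Then $D^*=\bigcup_lD_l$ is stable, by countable completeness. Define stable sets by recursion on formulas:
\begin{itemize}
\item $\|\vec v\res l\in Y\|_d$ is the unique stable set which contains a stem $u$ of length at least $l$ exactly when $u\res l\in Y$.
\item $\|\neg\varphi\|_d$ is the complement of $\|\varphi\|_d$.
\item $\|\bigvee_i\varphi_i\|_d=(\bigcup_i\|\varphi_i\|_d)^*$.
\item $\|\exists v\,\varphi\|_d=D^*$, where $u\in D$ if some $u'$ obtained by adding a coordinate to $u$ lies in $\|\varphi\|_{d'}$, for some $d'$ refining $d$ beyond $|u|$.
\end{itemize}
In the last clause $D$ contains almost all successors of its members, because the ultrafilter of $d'(u')$ projects onto that of $d(u)$.

If a set of stems appears at $l\ge n$, then it contains $\vec x\res(l+1)$ if and only if it contains almost all successors of $\vec x\res l$. Hence, for a stable set appearing at $n$, membership of $\vec x\res l$ does not depend on $l\ge n$. Also, if $D$ appears at $n$, then $\vec x\res n\in D^*$ if and only if $\vec x\res l\in D$ for some $l\ge n$.

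We now use induction on $\varphi$. Atomic formulas and negations are immediate. If $\vec x\res l\in\|\varphi_i\|_d$ for some $i$, then by elementarity there is such an $i$ appearing at $l$. This and the preceding paragraph deal with disjunctions.

Suppose that $\vec x\res l$ belongs to the set $D$ of the existential clause. There are witnesses $u'$ and $d'$ appearing at $l$. Let $y\res l$ be the new coordinate of $u'$. For $l'\ge l$ the type $d'((\vec x,y)\res l')$ is a reduct of a member of the type of $\vec x_{l'}$, so we can choose $y_{l'}$ realizing it. Then $(\vec x,y)$ follows $d'$, and $\varphi(\vec x,y)$ holds by induction. Conversely, if $y$ is a witness, then (R1) and the induction hypothesis put $\vec x\res l$ into $D$ for large $l$.
\end{proof}

This language is sufficient for our purposes. Let $\lambda'=j(\lambda)$. A \emph{name} is a sequence $\sigma=\langle h_l\mid l<\omega\rangle\in\cU^\omega$, where $h_l$ is a partial function from stems of length $l$ into $\lambda'$. Its value is
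\[
\sigma[\vec x]=\{h_l(\vec x\res l)\mid l<\omega\}.
\]
Every member of $(N^\omega)'$ is generated from $(N^0)'$ by ordinals below $\lambda$, and $\cU^0$ is closed under countable sequences. So, given a described $\vec x$, every countable subset of $\lambda'$ equals $\sigma[\hat a]$ for some name $\sigma$ appearing at $0$ and some $a$ as in (R2).

Let $B\subseteq\lambda'$ be in $(N^\omega)'$. Every member of $\C_{\lambda'}[B]$ is definable, over an earlier level, from ordinals and one countable set. A quantifier over a level can therefore be replaced by a disjunction over definitions and names, followed by $\exists v$. Recursion on the levels now translates each statement about $\C_{\lambda'}[B]$, with named parameters, into a formula of $\mathcal L$. The translation is carried out uniformly in $\cU^\omega$.

\begin{corollary}\label{cor:limit}
There are a sentence $\Psi$ of $\mathcal L$ and definable operations $\Theta_k$, depending only on $\cN^0$, such that the following hold for every tame chain starting from $\cN^0$.
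\begin{enumerate}
\item If the empty tuple follows $d$ from $0$ on, then $N^\omega$ is continuable if and only if $\emptyset\in\|\Psi\|_d$.
\item Suppose that $N^\omega$ is continuable. Let $\vec x$ follow $d$ from $0$ on, with all ranks at least $k$, and let $\vec\sigma$ be names appearing at $0$. Then the rank $k$ type of $\vec\sigma[\vec x]$ for the step from $N^0$ to $(N^\omega)^+$ is $\Theta_k(\vec\sigma,d)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Continuability is a conjunction of statements about the models $\C_{\lambda'}[B]$. This gives $\Psi$.

For (2), a set $X\in\cN^0$ of tuples from $S_{\lambda_0}$ has the form
\[
X=\{\vec y\mid(s,\vec y)\in[p]\text{ for some }p\in B_X\},
\]
where $s\in S_{\lambda_0}$ and $B_X\in N^0$ is a set of conditions. The image of $X$ under the step is defined in the same way from the image of $B_X$. To obtain that image, move $B_X$ to $N^\omega$, apply $j$, and apply the iteration in the definition of $(N^\omega)^+$. So the statement that $\vec\sigma[\vec x]$ lies in the image of $X$ is expressed by a formula $\varphi_{X,\vec\sigma}$ appearing at $0$. Put
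\begin{align*}
\Theta_0(\vec\sigma,d)&=\{X\mid\emptyset\in\|\varphi_{X,\vec\sigma}\|_d\},\\
\Theta_{k+1}(\vec\sigma,d)&=\{\Theta_k(\vec\sigma{}^\frown\sigma',d')\mid\sigma'\text{ is a name and }d'\text{ refines }d,\text{ with ranks}\ge k\}.
\end{align*}
These are evaluated in $\cU^0$, with refinement beyond $0$. The first is correct by Lemma~\ref{lem:prikry}. For the second, every further point is accounted for by (R2). Conversely every refinement is followed by some extension of $\vec x$, as in the proof of that lemma.
\end{proof}

\subsection{The iteration inside $M$}

Let $d_k$ be the description of the empty tuple whose value at stems of length $n$ is $t_{k+n}$.

\begin{lemma}\label{lem:identities}
For every $k$, the model $\cN_0$ satisfies:
\begin{enumerate}
\item $\Gamma_k(t_k,t_k)=t_k$;
\item $\Gamma_k(u_k,t_k)=t_k$;
\item $\emptyset\in\|\Psi\|_{d_k}$ and $\Theta_k(\emptyset,d_k)=t_k$.
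\end{enumerate}
\end{lemma}

\begin{proof}
We use the iteration of $V^1$, and compute cardinals in $M$. Call a pair of $\kappa$-stages $\nu<\nu'$ \emph{$k$-good} if the step from $N^\nu$ to $N^{\nu'}$ has rank $k$ type $t_k$.

\smallskip\noindent\emph{Claim 1. For all large $n$, the ordinals $\crit(F_\nu)$ with $(\nu_0,\nu)$ $k$-good include a cofinal subset of $\kappa^{+(n+1)}$.}

The model $\cN_0$ is a definable class of $M$, and its $E$-step is the restriction of $j\colon M\to M'$. Indeed the two maps agree on $S_\kappa$ and on the image of $M$, which generate $\cN_0$. The points of the $E$-step are thus represented by pairs $(f,b)\in M$, and their types of rank at most $k$ are definable in $M$.

Take $n$ so large that all types occurring hereditarily in $t_k$ lie in $V_{\kappa+n}$. Given $\beta<\kappa^{+(n+1)}$, choose $X\in M$ of size $\kappa^{+n}$, closed under $\kappa$-sequences, with $V_{\kappa+n}\cup(\beta+1)\subseteq X$. Choose it elementary in $(M,E)$ for the finitely many formulas defining these types. This uses replacement in $M$ for formulas mentioning $E$.

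Let $F$ be the collapse of the restriction of $E$ to $X$. Then $\beta<i^F(\kappa)<\kappa^{+(n+1)}$. The points of $i^F\res\cN_0$ are the points of the $E$-step represented in $X$. Since $X$ is elementary and contains all the relevant types, induction on rank shows that these points have the same types for both steps. So $\tp_k(i^F\res\cN_0)=t_k$.

It remains to identify this step. The model $V_F=\Ult(V^1,F)$ is closed under countable sequences, so it has the same Chang model as $V^1$. Let $\pi\colon V^1\to W^1$ and $\pi_F\colon V_F\to W^1$ be the iteration maps. By (K3), $\pi_F\circ i^F=\pi$. Put $\eta=i^F(\kappa)$. The generators of $F$ are below $\eta$, and $\pi_F[\eta]\subseteq\eta$. Hence
\[
\mathrm{Hull}^{W^1}(\eta\cup\ran\pi_F)=\mathrm{Hull}^{W^1}(\eta\cup\ran\pi).
\]
The two sides collapse to the models reached, in the two iterations, when the critical points first become at least $\eta$. These models are therefore equal, and $\eta$ is the image of $\kappa$ in them. As $\cf(\eta)>\omega$, Theorem~\ref{thm:card} shows that we are at a $\kappa$-stage $\nu$. Thus $i^F(N_0)=N^\nu$, and $i^F\res\cN_0$ is the step from $N_0$ to $N^\nu$. This proves Claim~1.

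For fixed $k$ and $n$, Claim~1 is a first order statement about $\cN_0$. So it holds with any $\kappa$-stage $\nu$ in place of $\nu_0$, and with $i_{0,\nu}(\kappa^{+(n+1)})$ in place of $\kappa^{+(n+1)}$. Counting functions and generators shows that these two cardinals are equal if $n>0$ and $\crit(F_\nu)<\kappa^{+(n+1)}$.

\smallskip\noindent\emph{Claim 2. $i_{0,\nu^*}(\kappa)=\kappa^{+\omega}$.}

By Claim~1 there is a limit $\nu$ of $\kappa$-stages, of cofinality $\omega$, with $i_{0,\nu}(\kappa)=\kappa^{+\omega}$. Suppose that $F_\nu$ has this critical point. By Lemma~\ref{lem:threads}(2), from some $\mu<\nu$ on all the extenders used are $\lhd$-below the preimages of $F_\nu$. They therefore lie in the images of
\[
Y=\Ult(M_\mu,G_\mu)|i^{G_\mu}(\crit(G_\mu)).
\]
By Lemma~\ref{lem:threads}(1), $|Y|<\kappa^{+\omega}$. Corollary~\ref{cor:bound} gives $|i_{\mu,\nu}(Y)|<\kappa^{+\omega}$. This is absurd, since $\kappa^{+\omega}\in i_{\mu,\nu}(Y)$. So $\nu=\nu^*$.

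\smallskip
Now \eqref{eq:absorb} says that the step from $N_0$ to any $N^\nu$, followed by the $E$-step of $N^\nu$, is the $E$-step of $N_0$. Taking $(\nu_0,\nu)$ to be $k$-good gives (1). Taking the $\kappa$-stage with critical point $\kappa^{+(n+1)}$, for large $n$, gives (2) by Lemma~\ref{lem:union}.

For (3), choose $\kappa$-stages $\nu_0<\nu_1<\cdots$, cofinal in $\nu^*$, with $(\nu_n,\nu_{n+1})$ $(k+n)$-good. We check that the resulting chain, with critical points $\lambda_n$, is tame. The $n$th step is definable in $\cN^{\nu_n}$ from $\lambda_{n+1}$, which is an ordinal of that model since $\lambda_{n+1}<\kappa^{+\omega}$. Each ordinal $\xi\le\lambda_{n+1}$ is generated in $N^{\nu_n}$ from $N_0$ and finitely many ordinals below $\lambda_n$. Enlarge a given countable set so that it contains each $\lambda_n$ and is closed under taking these generators. It then satisfies Definition~\ref{def:tame}(2).

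The limit of this chain is $N^{\nu^*}$, which is continuable. The step from $N_0$ to $(N^{\nu^*})^+$ is the $E$-step. Now apply Corollary~\ref{cor:limit}.
\end{proof}

\subsection{Conclusion of the proof}

Write $i_{\alpha,\beta}$ for the maps between the $\cN_\gamma$. Suppose that $\kappa_\gamma\le\xi<\kappa_{\gamma+1}$. Since $\kappa_{\gamma+1}=j(\kappa_\gamma)$, we can write $\xi=j(f)(b)$ with $f,b\in N_\gamma$. In turn $f$ and $b$ are generated from $N_0$ by finitely many ordinals below $\kappa_\gamma$. Call a countable set $a$ of ordinals \emph{closed} if, for every such $\xi\in a$, these ordinals can be chosen in $a$. Every countable set is contained in a closed one.

For $\cf(\alpha)\ne\omega$ put
\[
\cH_\alpha(a)=\{i_{0,\alpha}(f)(a\cap\kappa_\alpha)\mid f\in\cN_0\}.
\]
This set is closed under countable sequences and under operations definable in $\cN_\alpha$.

We prove by induction on $\gamma$ that $N_\gamma$ is continuable and that the following hold whenever $\alpha\le\gamma$ and $\cf(\alpha)\ne\omega$.
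\begin{enumerate}
\item[(I)] $\tp_k(i_{\alpha,\gamma+1})=t_k$ for all $k$.
\item[(II)] If $a$ is closed, then the type of $a\cap\kappa_{\gamma+1}$ for $i_{\alpha,\gamma+1}$, of any rank, belongs to $\cH_\alpha(a)$.
\end{enumerate}
The identities of Lemma~\ref{lem:identities} hold in each $\cN_\alpha$ by elementarity.

\smallskip\noindent\textsc{Case 1} ($\cf(\gamma)\ne\omega$ and $\alpha=\gamma$).
We have seen that $N_\gamma$ is continuable, and (I) is the definition of $t_k$. Since $a$ is closed, $a\cap\kappa_{\gamma+1}$ is represented by a countable sequence of pairs $(f,b)$ from $\cH_\gamma(a)$. Its types are definable from this sequence, which gives (II).

\smallskip\noindent\textsc{Case 2} ($\gamma>\alpha$ is a successor).
Compose $i_{\alpha,\gamma}$ with the $E$-step at $\gamma$. Lemma~\ref{lem:comp} and Lemma~\ref{lem:identities}(1) give (I). Lemma~\ref{lem:comp}, the induction hypothesis and Case~1 give (II).

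\smallskip\noindent\textsc{Case 3} ($\gamma>\alpha$ and $\cf(\gamma)>\omega$).
Apply Lemma~\ref{lem:union} to the chain consisting of $\alpha$ and the successor stages below $\gamma$. It gives $\tp_k(i_{\alpha,\gamma})=u_k$, and (I) follows from Lemma~\ref{lem:identities}(2).

For (II), the set $a\cap\kappa_\gamma$ equals $a\cap\kappa_\beta$ for some successor $\beta$ between $\alpha$ and $\gamma$. Its type for $i_{\alpha,\gamma}$ is $\Gamma_k(t,u_k)$, where $t\in\cH_\alpha(a)$ is its type for $i_{\alpha,\beta}$. Now compose with the $E$-step, as in Case~2.

\smallskip\noindent\textsc{Case 4} ($\cf(\gamma)=\omega$).
Take $\alpha=\alpha_0<\alpha_1<\cdots$ cofinal in $\gamma$, with $\alpha_n$ a successor for $n>0$. By (I) and (II) at earlier stages, the chain of steps $i_{\alpha_n,\alpha_{n+1}}$ is tame, and the empty tuple follows each $d_k$ from $0$ on. Corollary~\ref{cor:limit} and Lemma~\ref{lem:identities}(3) show that $N_\gamma$ is continuable and that (I) holds.

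Let $a$ be closed, and form $\hat a$ from $a\cap\kappa_\gamma$. By (II) at earlier stages, $\hat a$ follows from $0$ on a description $d\in\cH_\alpha(a)$ with all ranks at least $k$. Since $a$ is closed, $a\cap\kappa_{\gamma+1}=\sigma[\hat a]$ for a name $\sigma$ which comes from $\cU_0$. Its type is $\Theta_k(\sigma,d)$, which belongs to $\cH_\alpha(a)$. This proves (II).

\smallskip
It remains to compute the iteration from $N'_\gamma$ to $N_{\gamma+1}$. If $\cf(\gamma)\ne\omega$, it is definable in $\cU_\gamma$, which is closed under countable sequences. If $\cf(\gamma)=\omega$, each of its facts is expressed by a sentence $\varphi$ of $\mathcal L$. By Lemma~\ref{lem:prikry}, such a sentence holds if and only if $\emptyset\in\|\varphi\|_{d_0}$ in $\cU_\gamma$. The only further parameters are the $t_k$ and the sets of $E$-types of each rank and arity, each of which is definable in $\cN_\gamma$.

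In both cases Lemma~\ref{lem:vop} reduces the question to the forcing relation of $P_{\kappa_\gamma}$, which $N_\gamma$ reads from its own $\tau$. This completes the proof of the Main Lemma, and of the Main Theorem.\qed

\section{Questions and Problems}

Clause (2) of the Main Theorem reduces Mitchell's Question~5.4, on the lightface core model of $\C$, to the same question about the mouse $M|\kappa$. We have not carried out that computation.

\begin{question}
Suppose that $M$ satisfies determinacy. What is the fine structural form of $\HOD^\C$?
\end{question}

Theorems~\ref{thm:small} and~\ref{thm:card} assume $V=K$, while the Main Theorem assumes a Chang mouse. Between these lie universes in which forcing may have added arbitrary countable sequences.

\begin{question}
If there is no Chang mouse, must $\HOD^\C$ be a class generic extension of $K^\C$?
\end{question}

Section~\ref{sec:mainlemma} depends on a sequence of finite ranks tending to infinity. It has no evident analog for sequences of length $\omega_1$, and our results say nothing about the $\omega_1$-Chang model. The argument of Section~\ref{sec:upper} seems more general.

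\begin{question}
In an extender model, is $\HOD$ of the $\omega_1$-Chang model an iterate of the universe?
\end{question}

\end{document}
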